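\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Strong collapse of ring solitons for acoustic waves in media with positive dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that strong collapse occurs in the three-dimensional Kadomtsev--Petviashvili (KP) equation with positive dispersion and the usual quadratic nonlinearity. The collapsing solutions are axisymmetric. They can be chosen with any prescribed finite smoothness and with a finite Hamiltonian of either sign. Near the collapse time $T$ they have the form of a thin ring whose cross section is the two-dimensional lump. The radius of the ring vanishes as $(T-t)^{1/2}$, its thickness as $T-t$, and the amplitude grows as $(T-t)^{-1}$. All coefficients in these laws are found explicitly. The fraction of the wave energy captured by the singularity can be arbitrarily close to one. This regime lies outside the known quasiclassical hierarchy of collapses, in which the amplitude exponent does not exceed $3/4$. The proof combines a description of the ring and its radiation to arbitrary order with energy estimates backward in time.
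\end{abstract}

\maketitle

\section{Introduction}

Beams of weakly nonlinear sound in a medium with positive dispersion obey the KP-I equation \cite{KP}
\begin{equation}
\partial_x(u_t+6uu_x+u_{xxx})=\Delta_\perp u,\qquad (x,y)\in\mathbb R\times\mathbb R^2 . \label{KP}
\end{equation}
It conserves the momentum $P=\frac12\int u^2$, which is proportional to the wave energy, and the Hamiltonian
\[
\mathcal H=\tfrac12I_1+\tfrac12I_2-I_3,\qquad I_1=\int u_x^2,\quad I_2=\int|\nabla_\perp\partial_x^{-1}u|^2,\quad I_3=\int u^3 .
\]
At fixed $P$ the Hamiltonian has no lower bound, and the solitons of dimensions one, two and three are all unstable \cite{KP,KT,BonaLiu}. Numerical experiments \cite{KMS} indicate that the instability ends in a collapse, that is, in a singularity formed in finite time. A collapse is called strong if a finite part of $P$ enters the singularity, and weak otherwise.

The theory of this process is reviewed by Kuznetsov \cite{Kuz}. Self-similar substitutions in the quasiclassical equations give a hierarchy of regimes with amplitude $(T-t)^{-\alpha}$, $2/3\le\alpha\le3/4$, of which the last is strong. As that review points out, these are substitutions, and the existence of corresponding solutions is not established.

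Rigorous work on singularities has relied on the transverse virial identity of Turitsyn and Falkovich \cite{TF}, which gives blow-up for higher powers of the nonlinearity \cite{TF,Saut,Liu1}. Liu \cite{Liu2} has reported blow-up near three-dimensional solitons, by an argument of this kind, for a range of powers that includes the quadratic one. We do not use that result. A virial argument proceeds by contradiction. It gives neither the rate nor the shape of the singularity, and does not distinguish strong collapse from weak. To our knowledge, no collapse regime of (\ref{KP}) has been justified so far.

The aim of this paper is to construct a strong collapse and to find its asymptotics. The building block is the lump \cite{Manakov}
\[
Q(z)=2\partial_{z_1}^2\ln(|z|^2+3)=4\,\frac{z_2^2-z_1^2+3}{(|z|^2+3)^2}.
\]

\medskip\noindent{\bf Theorem.} {\it Fix an integer $m\ge2$, a number $\delta>0$ and a sign. There exist $T>0$ and a real axisymmetric solution $u\in C([0,T);H^m(\mathbb R^3))$ of (\ref{KP}), with $|y|u\in L^2$ and with a finite Hamiltonian of the chosen sign, such that, as $\tau=T-t\to0$,
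\begin{equation}
u=\frac1\tau\,Q\!\left(\frac{x+|y|^2/(8\tau)-X(t)}{\sqrt\tau},\ \frac{|y|-R(t)}{\tau}\right)+u_*(x,y)+o(1)\quad\mbox{in }L^2(\mathbb R^3). \label{main}
\end{equation}
Here $\|u_*\|_2\le\delta$ and
\[
R=\frac{4}{\sqrt3}\sqrt\tau\,\big(1+O(\tau^{1/4})\big),\qquad X=\frac43\ln\frac1\tau+O(\tau^{1/4}).
\]
The momentum of the first term in (\ref{main}) tends to $P_c=32\pi^2/(3\sqrt3)$, and
\begin{equation}
\tau\max|u|\to\tfrac43,\qquad \tau I_j\to\tfrac43P_c\quad(j=1,2,3). \label{rates}
\end{equation}}

The scaling $u\to\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ replaces $P_c$ by $P_c/\lambda$, so any amount of momentum can be captured. Solutions with bounded $u_x$ are determined by their initial data, by the $L^2$ estimate for a difference. Thus the singularity is not an effect of nonuniqueness.

The closest earlier results concern the nonlinear Schr\"odinger equation. For it, contracting soliton shells were predicted in \cite{DZR,FGW} and constructed in \cite{MRS,HPR}. From Merle, Rapha\"el and Szeftel \cite{MRS} we take the general plan, which goes back to \cite{Merle}: a very accurate approximate solution is corrected by integrating backward from the singularity. Their expansion uses the exponential decay of the soliton. The lump decays only as $|z|^{-2}$, and its tails do not follow the ring adiabatically. We therefore couple the ring to a separate equation for its radiation, in the spirit of inner--outer gluing \cite{DPW}. The nonlinearity of (\ref{KP}) also loses a derivative. We deal with this by estimating time derivatives in place of spatial ones, as in \cite{Kato}. The only nonelementary property of the lump that we need is the spectral theorem of Liu and Wei \cite{LW}.

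The paper is organized as follows. Section II collects the properties of the lump and derives the equations of motion of the ring. Section III describes the ring together with its radiation, with an error smaller than a prescribed power of $\tau$. Section IV shows that axisymmetric perturbations grow backward in time at most as a fixed power. In Section V we obtain the exact solution and compare it with the quasiclassical hierarchy. Open questions are listed in the conclusion.

\section{General properties of the KP equation and ring solitons}

\subsection{Hamiltonian structure and the lump}

Let $(k,l)$ be the wave vector dual to $(x,y)$, and let $\Lambda$ be the operator with symbol $k^2+|l|^2/k^2$. Equation (\ref{KP}) reads $u_t=\partial_x(\Lambda u-3u^2)$. We write $\|f\|_E=\|(1+\Lambda)^{1/2}f\|_2$ for the energy norm, $S(t)=e^{t\partial_x\Lambda}$ for the linear group, and $\langle y\rangle=(1+|y|^2)^{1/2}$.

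In two dimensions the lump satisfies $Q=3M_0(Q^2)$, where $M_0=(1+\Lambda)^{-1}$. Direct integration and the virial relations \cite{KT,Kuz} give
\begin{equation}
\int Q^2=\frac{8\pi}3,\qquad \int(\partial_1Q)^2=\int Q^3=2\int(\partial_2\partial_1^{-1}Q)^2=\frac23\int Q^2 . \label{int}
\end{equation}
Put $L=1+\Lambda-6Q$. Theorems 1 and 2 of \cite{LW} state that {\it every smooth solution of $\partial_1^2L\phi=0$ tending to zero at infinity is a combination of $\partial_1Q$ and $\partial_2Q$, and that $L$ has exactly one negative eigenvalue, counted with multiplicity.}

Let $Z_j$ be the product of $\partial_jQ$ and a fixed nonnegative bump function supported in the unit disc, where $Q>0$. The matrices $\int Z_i\partial_jQ$ and $\int Z_iQ\partial_jQ$ are then positive definite. We need two consequences of \cite{LW}.

(i) {\it The following operator is invertible on $L^2\times\mathbb R^2$:}
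\begin{equation}
(F,c)\mapsto\Big(F-6QM_0F+\sum c_jZ_j,\ \int FZ_1,\ \int FZ_2\Big). \label{border}
\end{equation}
Indeed, the symbol of $M_0$ is $O((1+|k|+|l|)^{-1})$. Hence $QM_0$ is compact, the index is zero, and $L^2$ solutions of $\phi=6M_0(Q\phi)$ belong to all Sobolev spaces. Suppose that the image of $(F,c)$ vanishes. Pairing with $\partial_jQ$ gives $c=0$. Then $M_0F\in\ker L$, so $F$ is a combination of the $Q\partial_jQ$, and the last two conditions give $F=0$.

(ii) {\it If $\omega\ne0$ has finite energy and is orthogonal to $Q,Z_1,Z_2$, then $\int\omega L\omega>0$.} The argument is the standard one \cite{GSS}. Let $\dot Q$ be the derivative of $\nu Q(\sqrt\nu z_1,\nu z_2)$ at $\nu=1$. Then $L\dot Q=-Q$ and $\int\dot QL\dot Q=-\frac14\int Q^2<0$. Since there is only one negative direction, the form is nonnegative on the $L$-orthogonal complement of $\dot Q$, which is $Q^\perp$. There it vanishes only on $\ker L$, and the conditions involving $Z_j$ exclude this kernel.

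\subsection{Lens variables}

We use an analogue of Talanov's lens transformation \cite{Talanov}:
\[
s=-\ln\tau,\quad h=\sqrt\tau,\quad \eta=y/h,\quad r=|\eta|,\quad \xi=x+r^2/8-\kappa s,\quad \kappa=4/3 .
\]
A prime will denote $d/ds$, so that $h'=-h/2$. We have
\begin{equation}
\tau\partial_t=\partial_s+\tfrac12\eta\cdot\nabla_\eta+(r^2/8-\kappa)\partial_\xi,\qquad h\nabla_y=\nabla_\eta+\tfrac14\eta\,\partial_\xi . \label{chain}
\end{equation}
The derivative in $s$ at fixed $(\xi,\eta)$ is therefore $D=\tau\partial_t-\frac12y\cdot\nabla_y+\kappa\partial_x$. The substitution $v=hu$ preserves the $L^2$ norm and gives
\begin{equation}
v_s=\partial_\xi\big[(\kappa-r^2/16)v-h^2v_{\xi\xi}+\partial_\xi^{-2}\Delta_\eta v-3hv^2\big]. \label{lens}
\end{equation}

Let the ring be situated at $\xi=a(s)$, $r=\rho(s)$. Put $\zeta=(\xi-a,r-\rho)$ and define $p,\nu,n$ by
\begin{equation}
\rho'=2p,\qquad a'=\nu+p^2+\rho^2/16-\kappa,\qquad n=\rho\sqrt\nu . \label{frame}
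\end{equation}
Until the end of Section III, $\partial_j=\partial/\partial\zeta_j$, and $\partial_s$ is taken at fixed $\zeta$. For an axisymmetric function $u=\tau^{-1}\partial_1^2q$ we obtain the identity
\begin{equation}
u_t-\partial_x(\Lambda u-3u^2)=\tau^{-2}\partial_x\big[(A+B)q+3(\partial_1^2q)^2\big], \label{qeq}
\end{equation}
where
\[
A=-\nu\partial_1^2-(\partial_2+p\partial_1)^2+h^2\partial_1^4,\qquad
B=\partial_1(\partial_s+\tfrac12)+\frac{\zeta_2(2\rho+\zeta_2)}{16}\partial_1^2-\frac{1}{\rho+\zeta_2}\partial_2 .
\]

\subsection{Motion of the ring}

The equation $Aq_0+3(\partial_1^2q_0)^2=0$ has the solution
\[
q_0=2h^2\ln(|z|^2+3),\qquad \varphi_0=\partial_1^2q_0=\nu Q(z),\qquad z=h^{-1}\big(\sqrt\nu(\zeta_1-p\zeta_2),\ \nu\zeta_2\big).
\]
As in the adiabatic theory of soliton filaments \cite{Kev}, the motion is determined by projecting $Bq_0$ on the translation modes. Let $B^0=\partial_1(\partial_s+\frac12)+\frac18\rho\zeta_2\partial_1^2-\rho^{-1}\partial_2$ be the main part of $B$, and let $(f,g)=h^{-2}\int fg\,d\zeta$. By (\ref{int}) and parity,
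\[
\mathcal P:=(\varphi_0,\varphi_0)=\frac{8\pi}{3}\sqrt\nu,\qquad (\varphi_0,\partial_1\partial_2q_0)=-p\mathcal P,\qquad (\partial_1\partial_2q_0,\partial_1\partial_2q_0)=(p^2+\nu/3)\mathcal P .
\]
Integration by parts now yields
\begin{equation}
\begin{split}
(B^0q_0,\partial_1\varphi_0)&=-\frac{\mathcal P'}2-\frac{p\mathcal P}\rho=-\frac{\mathcal P}{2n}f_1,\\
(B^0q_0,\partial_2\varphi_0)&=\frac{(p\mathcal P)'}2-\frac{\rho\mathcal P}{16}+\Big(p^2+\frac\nu3\Big)\frac{\mathcal P}\rho=\frac{\mathcal P}4\Big(f_2+\frac{\rho'}nf_1\Big),
\end{split}\label{proj}
\end{equation}
where
\begin{equation}
f_1=n',\qquad f_2=\rho''-\frac\rho4+\frac{4n^2}{3\rho^3}. \label{ode}
\end{equation}
We write the right-hand sides of (\ref{proj}) as $\mathsf Cf$, where $\mathsf C$ is an invertible triangular matrix.

For $f=0$ the momentum of the ring is conserved, and its radius $R=h\rho$ satisfies
\begin{equation}
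\frac{d^2R}{dt^2}=-\frac{4n^2}{3R^3}. \label{fall}
\end{equation}
This describes a fall to the center in an inverse square potential. We shall work near the solution $\rho=n=\rho_0:=4/\sqrt3$, for which $\nu=1$ and $p=a'=0$.

The radiation makes $f$ small but nonzero. Fix a large integer $J$ and consider $s\ge s_0$, where $s_0$ is large depending on $J$. Put $h_0=h(s_0)$. Constants implied by $\lesssim$ and $O(\cdot)$ never depend on $s$ or $s_0$. Suppose that
\begin{equation}
|\partial_s^if|\le h^{1/2},\qquad i\le J. \label{fball}
\end{equation}
We solve (\ref{ode}) by setting $n=\rho_0-\int_s^\infty f_1$ and $\rho=\rho_0+\sigma$, where
\begin{equation}
\sigma(s)=\pm h_0^{1/2}e^{s_0-s}-\frac12\int_{s_0}^\infty e^{-|s-\tilde s|}\Big[f_2+\frac\rho4-\frac{4n^2}{3\rho^3}-\sigma\Big]d\tilde s . \label{sigma}
\end{equation}
The sign is the one chosen in the Theorem. The bracket equals $f_2+O(\sigma^2+|n-\rho_0|)$, so (\ref{sigma}) is a contraction in the norm $\sup h^{-1/2}|\sigma|$. We then find $a$ from (\ref{frame}) with $a(\infty)=0$. As a result,
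\begin{equation}
a,\ \rho-\rho_0,\ p,\ \nu-1=O(h^{1/2})\quad\mbox{together with $J+1$ derivatives.} \label{par}
\end{equation}

\section{Radiation from the ring}

\subsection{Near and far fields}

The operator $B$ is small compared with $A$ only close to the ring and at large wave numbers. We therefore introduce intermediate scales
\[
\theta=1/100,\qquad K=h^{-\theta},\qquad \mu=hK,\qquad \ell=K^{-1/2}.
\]
Let $\psi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi=\psi(|\zeta|/\ell)$, and let $\Pi=\psi(|\nabla_\zeta|/K)$ be the filter that keeps long waves. We seek an approximate solution in the form
\begin{equation}
U=U^{\rm in}+b,\qquad U^{\rm in}=\tau^{-1}\partial_1^2\big(\chi(q_1+q_2)\big),\qquad q_1=(1-\Pi)q_0,\quad q_2=-A^{-1}(1-\Pi)F . \label{U}
\end{equation}
The unknowns are the source $F(s,\zeta)$, the force $f(s)$ and the far field $b(t,x,y)$. We write $\varphi_i=\partial_1^2q_i$ and $M=-\partial_1^2A^{-1}$, so that $\varphi_2=M(1-\Pi)F$.

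The source is assumed to satisfy, for almost all $s\ge s_0$,
\begin{equation}
\|F\|_J:=\max_{i,|\alpha|,|\beta|\le J}h^{-1}\big\|(K\zeta)^\beta(h\nabla)^\alpha\partial_s^iF\big\|_{L^2(d\zeta)}\le h^{9/10}. \label{Fball}
\end{equation}
By the Sobolev inequality in the variable $\zeta/h$, $\|F_1F_2\|_J\lesssim\|F_1\|_J\|F_2\|_J$. At wave numbers larger than $K$, each $s$-derivative preserves the size of the symbol of $A^{-1}$, and each derivative in the wave vector gains $K^{-1}$. Hence
\begin{equation}
K^2\|q_2\|_J+K\|\nabla q_2\|_J+\|\nabla^2q_2\|_J\lesssim h^{9/10}. \label{q2}
\end{equation}
In the variable $z$, $\Pi$ is the convolution with a Schwartz kernel of width $1/\mu$, with unit integral and vanishing higher moments. For $|\alpha|\ge1$ and any $d$ this gives
\begin{equation}
|\partial_z^\alpha\Pi q_0|\lesssim h^2\mu^{|\alpha|}\langle\mu z\rangle^{-|\alpha|},\qquad
|\partial_z^\alpha q_1|\lesssim h^2\langle z\rangle^{-|\alpha|}\langle\mu z\rangle^{-d}. \label{q1}
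\end{equation}
To check these bounds, one places all derivatives but one on the kernel when $\mu|z|\le1$, and uses Taylor's formula when $\mu|z|\ge1$. The second bound holds for $\alpha=0$ with an extra factor $\ln(1/\mu)$. The first $J+1$ derivatives in $s$ obey the same bounds, because $\partial_sz$ is linear in $z$ with bounded coefficients.

To avoid losing derivatives we make two regularizations, whose effect is estimated in Section III\,D. First, $B_\ell$ denotes $B$ with $\partial_sq$ replaced by the difference $\ell^{-1}\sum_{j=0}^J\gamma_jq(s+j\ell)$, with coefficients that make it exact on polynomials of degree $J$. Second, $\Pi_{\rm f}$ denotes the multiplier $\psi(|(k,hl)|/K^2)$ in the original variables. Let $\vartheta$ be a smooth step, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. We shall solve the system
\begin{align}
F-6\varphi_1M(1-\Pi)F&=G:=(Aq_1+3\varphi_1^2)+\chi Bq_1+\chi B_\ell q_2+3\varphi_2^2+6\chi(\varphi_1+\varphi_2)\tau b, \label{near}\\
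b_t-\partial_x\Lambda b&=-\vartheta(s-s_0)\,\partial_x\Pi_{\rm f}\,g,\qquad g=3b^2+\tau^{-2}\chi\Pi F,\qquad b|_{s=s_0}=0. \label{far}
\end{align}
Thus the long-wave part of the source, which cannot be treated adiabatically, is emitted into the far field.

\subsection{Far field}

Let $f$ and $F$ satisfy (\ref{fball}) and (\ref{Fball}). Denote by $\Gamma$ any of the operators
\[
(\tau/K)^jK^{-\alpha_1}(h/K)^{|\alpha_\perp|}\,\partial_t^j\partial_x^{\alpha_1}\partial_y^{\alpha_\perp}D^i,\qquad i+j\le J,\quad|\alpha|\le2J,
\]
and put
\[
[b]_1=\max_\Gamma\|\widehat{\Gamma b}\|_{L^1},\qquad [b]_2=\max_\Gamma\|\langle y\rangle\Gamma b\|_{L^2}.
\]
The first norm controls $\|\Gamma b\|_\infty$, and $[b_1b_2]_i\lesssim[b_1]_1[b_2]_i$ for $i=1,2$. For a given $g$, the solution of (\ref{far}) satisfies
\begin{equation}
[b]_i(s)\lesssim\int_{s_0}^s\tau K^2[g]_i\,d\tilde s,\qquad i=1,2. \label{duh}
\end{equation}

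To prove this, write $b=\int S(t-\tilde t)\mathcal S(\tilde t)d\tilde t$, where $\mathcal S$ is the right-hand side of (\ref{far}). The derivatives $\partial_t,\partial_x,\partial_y$ pass directly to $\mathcal S$, since it vanishes near the initial time. Their prefactors in $\Gamma$ decrease with time and so can be taken under the integral. For $D$, an integration by parts in $\tilde t$ and the relation $[-\frac12y\cdot\nabla,\Delta_\perp]=\Delta_\perp$ give
\[
D\int(t-\tilde t)^jS(t-\tilde t)\mathcal S\,d\tilde t=\int(t-\tilde t)^jS(t-\tilde t)\big(D-1-j+(t-\tilde t)\partial_x^3\big)\mathcal S\,d\tilde t .
\]
On the Fourier support of $\mathcal S(\tilde t)$ we have $|k|\le2K^2$ and $(t-\tilde t)|k|^3\lesssim\tau K^6\le1$, with $\tau$ and $K$ taken at time $\tilde t$. The commutators of $D$ and $\tau\partial_t$ with $\Pi_{\rm f}$ are multipliers of the same type as $\Pi_{\rm f}$. The group $S$ preserves the modulus of the Fourier transform. Finally, commuting $y$ with $S(t-\tilde t)$ produces $2(t-\tilde t)\partial_x^{-1}\nabla_y$ up to sign, which on $\mathcal S$ is bounded by $O(hK^2)$ times the norm of $g$. This proves (\ref{duh}).

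Next consider the source $\chi\Pi F$. It is supported near the ring, and its norm in $L^2(d\xi d\eta)$ is $O(h^{19/10})$. Each spatial derivative costs a factor $K$, and by (\ref{chain}) so does $\tau\partial_t$. The operator $D=\partial_s-a'\partial_1-\rho'\partial_2$ costs only a constant, because $h^{1/2}K\le1$. The $L^1$ norm of a Fourier transform is invariant under dilations and is bounded by the $H^2$ norm in $(x,\eta)$. Therefore
\[
\tau K^2[\tau^{-2}\chi\Pi F]_1\lesssim h^{-1/10}K^4=h^{-0.14},\qquad
\tau K^2[\tau^{-2}\chi\Pi F]_2\lesssim h^{9/10}K^2=h^{0.88}.
\]
If $[b]_1\le h^{-1/5}$, the quadratic term enters (\ref{duh}) with the factor $\tau K^2h^{-1/5}$, whose integral is small. By the contraction principle, (\ref{far}) has an axisymmetric solution for all $s\ge s_0$, with
\begin{equation}
[b]_1\le h^{-1/5},\qquad [b]_2\le h_0^{4/5},\qquad h\|b\|_E\lesssim h^{0.88}. \label{b}
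\end{equation}
The last bound follows by applying $\partial_x$ and $\partial_x^{-1}\nabla_y$ to the Duhamel integral. That integral converges absolutely in $L^2$ up to $t=T$. Hence $b\to u_*$ in $L^2$, with $\|u_*\|_2\le h_0^{4/5}$.

\subsection{Near field}

We estimate each term of $G$ in two ways: in the norm $\|\cdot\|_J$, and by its projections on $h\partial_j\varphi_0=O(\langle z\rangle^{-3})$. The results are
\[
\begin{array}{c|ccccc}
 & Aq_1+3\varphi_1^2 & \chi Bq_1 & \chi B_\ell q_2 & 3\varphi_2^2 & 6\chi(\varphi_1+\varphi_2)\tau b\\ \hline
\mbox{norm} & O(\mu) & O(\mu) & O(\ell h^{9/10}) & O(h^{9/5}) & O(h^{9/5})\\
\mbox{projection} & O(\mu^2) & \ h(\mathsf Cf)_j+O(h\mu)\ & O(h^{19/10}/\ell) & O(h^{9/5}) & O(h^{9/5})
\end{array}
\]
The estimates of the projections also hold for $J$ derivatives in $s$, since all the bounds used below do.

The first term equals $3\Pi(\varphi_0^2)-6\varphi_0\Pi\varphi_0+3(\Pi\varphi_0)^2$, which is $O(\mu^2)$. Together with (\ref{q1}) this gives the pointwise bound $\mu^2\langle\mu z\rangle^{-d}$, and hence both estimates.

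For the second term, (\ref{q1}) gives $|\chi Bq_1|\lesssim h\langle z\rangle^{-1}\langle\mu z\rangle^{-d}$ and $|\chi Bq_1-B^0q_0|\lesssim h\mu$. We then use (\ref{proj}).

In the third term we have $|\zeta_2|\le2\ell$. The difference quotient costs $\ell^{-1}$ and acts on $\partial_1q_2$, which carries the factor $K^{-1}=\ell^2$ by (\ref{q2}). This gives the norm. For the projection of the part containing $\zeta_2\partial_1^2q_2$, we use $|z|\nabla Q\in L^2$, which gains a factor $h$. The other parts contain only first spatial derivatives of $q_2$, and we move $h\partial_j$ onto them by parts.

The fourth term is bounded by the product inequality. For the fifth we use $\partial_s=D+a'\partial_\xi+\rho'\partial_r$, (\ref{chain}) and (\ref{b}). They give $\partial_s^i(h\nabla)^\alpha(\tau b)=O(h^{9/5})$ on the support of $\chi$.

Given $(F,f)$, we now define $\tilde F$ and $c=(c_1,c_2)$ by
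\begin{equation}
\mathcal T\tilde F+\sum c_jZ_j(z)=G,\qquad(\tilde F,Z_j)=0,\qquad \mathcal T=1-6\varphi_1M(1-\Pi). \label{LS}
\end{equation}
In the variable $z$ the operator $\varphi_0M$ is $QM_0$. We also have $\|\Pi\varphi_0\|_\infty\lesssim\mu^2$, and $\Pi$ maps $L^2(dz)$ to $L^\infty$ with norm $O(\mu)$. Thus the operator in (\ref{LS}) differs from (\ref{border}) by $O(\mu)$, and it is uniformly invertible. Its first $J$ derivatives in $s$ are bounded operators, so those of its inverse are bounded as well.

Weights and spatial derivatives are recovered from the equation $\tilde F=G-\sum c_jZ_j+6\varphi_1M(1-\Pi)\tilde F$. The factor $\varphi_1$ absorbs any power of $K\zeta$, and $M$ gains one derivative $h\nabla$. Consequently, for large $s_0$,
\[
\|\tilde F\|_J\lesssim\|G\|_J\lesssim\ell h^{9/10},\qquad\mbox{so that}\quad\|\tilde F\|_J\le h^{9/10}.
\]

From $\partial_j\varphi_0=6M(\varphi_0\partial_j\varphi_0)$ we obtain
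\[
\mathcal T^*(h\partial_j\varphi_0)=6M\Pi(\varphi_0\,h\partial_j\varphi_0)+6M(1-\Pi)\big((\Pi\varphi_0)\,h\partial_j\varphi_0\big),
\]
which is $O(\mu)$ in $L^2(dz)$. Define
\[
\tilde f=f-h^{-1}\mathsf C^{-1}\big(G-\mathcal T\tilde F,\,h\partial_j\varphi_0\big)_{j=1,2}.
\]
By the table, $f$ cancels, and $\tilde f=O(h^{4/5})$ together with $J$ derivatives.

Thus $(F,f)\mapsto(\tilde F,\tilde f)$ maps the convex set defined by (\ref{fball}) and (\ref{Fball}) into itself. This set is compact for locally uniform convergence in $s$ with values in $L^2\times\mathbb R^2$, by the Rellich and Arzel\`a--Ascoli theorems. The map is continuous in this topology. Indeed, the parameters converge by dominated convergence in their defining integrals, and their low derivatives converge by interpolation. On bounded intervals $b$ depends continuously on its source, so $G$ and the solution of (\ref{LS}) converge in $L^2$.

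The Schauder--Tychonoff theorem gives a fixed point. At it the projections of $G-\mathcal TF=\sum c_jZ_j$ vanish, so $c=0$. We have therefore solved (\ref{near}) and (\ref{far}), and moreover
\begin{equation}
f=O(h^{4/5}). \label{f45}
\end{equation}

\subsection{Accuracy of the approximation}

Put $q=q_1+q_2$ and $\varphi=\partial_1^2q$. By (\ref{qeq}),
\begin{equation}
U^{\rm in}_t=\partial_x\big(\Lambda U^{\rm in}-3(U^{\rm in})^2-6bU^{\rm in}+\tau^{-2}\mathcal R\big),\qquad
\mathcal R=(A+B)(\chi q)+3\tau^2(U^{\rm in})^2+6\tau^2bU^{\rm in}. \label{inner}
\end{equation}
Since $Aq_2=\Pi F-F$, equation (\ref{near}) says that
\[
Aq+\chi Bq_1+\chi B_\ell q_2+3\varphi^2+6\chi\varphi\tau b=\Pi F .
\]
Hence $\mathcal R-\chi\Pi F$ consists of $\chi(B-B_\ell)q_2$ and of terms supported in $|\zeta|\ge\ell$. For $s\ge s_1:=s_0+1$ we get
\[
U_t=\partial_x(\Lambda U-3U^2+e),\qquad e=\tau^{-2}(\mathcal R-\chi\Pi F)+(1-\Pi_{\rm f})g .
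\]
Each contribution to $e$ contains a large power of $h$. In the region $|\zeta|\ge\ell$ we have $K|\zeta|\ge1/\ell$, so the weights in (\ref{q2}) and (\ref{q1}) give $\ell^J$. By Taylor's formula, the $i$-th derivative of the error of the difference quotient is $O(\ell^{J-1-i})$. On the support of $1-\Pi_{\rm f}$, each spatial derivative available in $[g]_2$ gains $K^{-1}$. On the other hand, each derivative in $t,x,y$ costs only a fixed power of $1/h$. Therefore, {\it for any $N$ and $d$, one can choose $J$ so that}
\begin{equation}
\|\langle y\rangle\partial_t^j\partial^\alpha e\|_2\lesssim h^N,\qquad \|\langle y\rangle\partial_t^j\partial^\alpha U\|_2\lesssim h^{-C(d)},\qquad j+|\alpha|\le d,\quad s\ge s_1. \label{acc}
\end{equation}
The exponent $C(d)$ does not depend on $J$. The first bound also holds for $\tau^{-2}(\mathcal R-\chi\Pi F)$ separately.

\section{Perturbations of the ring}

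The internal frequency of the ring is of order $1/h$ in the time $s$. A crude estimate would therefore allow perturbations to grow as $e^{C/h}$. We show that axisymmetric ones grow backward in time at most as a power of $h$. In this section {\it all constants are independent of $J$}. This is possible because every $J$-dependent term below carries a positive power of $h$, and is absorbed by increasing $s_0$.

We work in $L^2(d\xi d\eta)$, with scalar product $\langle\cdot,\cdot\rangle$ and $\nabla=\nabla_\eta$. Put $W=\tau U$, $V=hU^{\rm in}$, and
\[
\|v\|_*^2=\int(1+r^2)v^2+h^2v_\xi^2+|\nabla\partial_\xi^{-1}v|^2,\qquad d_s=D+a'\partial_\xi+\frac{\rho'}\rho(\eta\cdot\nabla+1).
\]
The derivative $d_s$ follows the ring and satisfies $\langle v_1,v_2\rangle'=\langle d_sv_1,v_2\rangle+\langle v_1,d_sv_2\rangle$. The linearization of (\ref{lens}) with a force $\mathcal N$ is
\begin{equation}
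d_sv=\partial_\xi\mathcal Lv+\mathcal N,\qquad
\mathcal L=\kappa+a'-\frac{r^2}{16}-h^2\partial_\xi^2+\partial_\xi^{-2}\Delta+\frac{\rho'}\rho\partial_\xi^{-1}(\eta\cdot\nabla+1)-6W, \label{lin}
\end{equation}
and $\mathcal L$ is symmetric. We shall prove that {\it an axisymmetric solution vanishing for large $s$ satisfies}
\begin{equation}
\|v(s)\|_*\le Ch^{-1}\int_s^\infty e^{C(\tilde s-s)}\|\mathcal N(\tilde s)\|_*\,d\tilde s . \label{stab}
\end{equation}
We need this only when $v$, $\partial_\xi(Wv)$ and $\mathcal N$ are continuous in the norm $\|\cdot\|_*$. The linear flow is strongly continuous in this norm. The identities below are therefore justified by approximation with Schwartz functions whose spectra avoid $k=0$.

\subsection{Neutral modes}

The two translation modes of the lump are generated by shifts of the ring in $x$ and in $t$. Accordingly, we put
\[
Y_1=h^2U^{\rm in}_x=hV_\xi,\qquad Y_2=h^4U^{\rm in}_t=h\big(D+\tfrac12\eta\cdot\nabla+(r^2/8-\kappa)\partial_\xi+\tfrac12\big)V .
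\]
Up to $o(1)$ in $L^2$, these equal $h^{-1}Q_{z_1}$ and $h^{-1}(\frac12\rho_0Q_{z_2}-\frac23Q_{z_1})$. Differentiation of (\ref{inner}) gives
\begin{equation}
(d_s+j-\tfrac12)Y_j=\partial_\xi(\mathcal LY_j+g_j),\qquad j=1,2, \label{Y}
\end{equation}
where $g_1=h^4[\partial_x(\tau^{-2}\mathcal R)-6U^{\rm in}b_x]$ and $g_2=h^6[\partial_t(\tau^{-2}\mathcal R)-6U^{\rm in}b_t]$. Derivatives of $\chi\Pi F$ and $b$ in the lens variables cost at most $K$, and those of $V$ cost $1/h$. Hence
\begin{equation}
\|g_j\|_2+\|\partial_\xi g_j\|_*\le h^{3/2}. \label{gj}
\end{equation}

In the ring coordinates, $d_s=\partial_s|_\zeta+(\rho'/\rho)(\zeta_2\partial_2+1)$. This operator preserves the bounds (\ref{q1}). On $\chi q_2$ it costs at most $h^{-1/2}$, which is compensated by the factor $h^{9/10}$ in (\ref{q2}). Therefore
\[
\|d_sV\|_2+\|Y_j\|_*\lesssim1,\qquad\|\partial_\xi^{-1}Y_j\|_2+\|d_s\partial_\xi^{-1}Y_j\|_2\lesssim h .
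\]
Integrating (\ref{Y}) in $\xi$, we obtain the first of the relations
\begin{equation}
\|\mathcal LY_j\|_2\lesssim h,\qquad\langle Y_1,V\rangle=0,\qquad\langle Y_2,V\rangle=h\langle d_sV,V\rangle=O(h). \label{LY}
\end{equation}
The other two follow from the definition of $Y_j$. The same pointwise bounds, together with (\ref{chain}) and (\ref{b}) for the far field, give
\begin{equation}
\Big|\Big(D+a'\partial_\xi+\frac{\rho'}\rho\eta\cdot\nabla\Big)W\Big|\lesssim1+r^2,\qquad|W_\xi|\lesssim1\ \mbox{ for }r\ge3, \label{W}
\end{equation}
and
\begin{equation}
\|W-Q(\zeta/h)\|_\infty+\|V-h^{-1}Q(\zeta/h)\|_2\to0\quad\mbox{as }h\to0. \label{close}
\end{equation}

\subsection{Energy estimate}

Put $\hat Z_j=h^{-1}Z_j(z)$. The matrix $\langle Y_i,\hat Z_j\rangle$ is uniformly invertible, so we can write
\[
v=\omega+\alpha_1Y_1+\alpha_2Y_2,\qquad\langle\omega,\hat Z_j\rangle=0 .
\]
To compensate for the term $-r^2/16$ in $\mathcal L$, choose a smooth $\Phi(r)\ge0$, equal to $0$ for $r\le3$ and to $r^2$ for $r\ge4$. Then $\kappa-r^2/16+\Phi$ is comparable to $1+r^2$, and $\Phi Y_j=0$ because $\rho_0<3$. Let $\mathcal E=\langle(\mathcal L+\Phi)\omega,\omega\rangle$. We claim that, for some constant $C_0$ and small $h$,
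\begin{equation}
\mathcal E+C_0\langle\omega,V\rangle^2\gtrsim\|\omega\|_*^2 . \label{coer}
\end{equation}

Otherwise there is a sequence with $h\to0$, $\mathcal E\le o(1)$, $\langle\omega,V\rangle\to0$ and
\[
\int(\kappa-r^2/16+\Phi)\omega^2+h^2\omega_\xi^2+|\nabla\partial_\xi^{-1}\omega|^2=1 .
\]
The terms containing $a'$ and $\rho'$ are $o(1)$, so $6\int W\omega^2\ge1-o(1)$. Consider the functions $(2\pi\rho_0)^{1/2}h\,\omega(a+hz_1,\rho+hz_2)$. They are locally bounded in $H^{1/2}$, because $2|l|\le k^2+l^2/k^2$. A subsequence thus converges in $L^2_{\rm loc}$ to a function $\omega_\infty$ orthogonal to $Q,Z_1,Z_2$. Since $\kappa-\rho_0^2/16=1$, its two-dimensional energy norm is at most $1$. By (\ref{close}) and the decay of $Q$, we have $6\int Q\omega_\infty^2\ge1$. Hence $\omega_\infty\ne0$ and $\int\omega_\infty L\omega_\infty\le0$, contrary to property (ii) of Section II.

By (\ref{lin}) and (\ref{Y}),
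\[
d_s\omega=\partial_\xi\mathcal L\omega-\sum\beta_jY_j+\mathcal N_1,\qquad\beta_j=\alpha_j'-(j-\tfrac12)\alpha_j,\qquad\mathcal N_1=\mathcal N-\sum\alpha_j\partial_\xi g_j .
\]
We differentiate the orthogonality conditions and use $\|\partial_\xi\hat Z_j\|_*\lesssim h^{-1}$ and $\|d_s\hat Z_j\|_2\lesssim1$. This gives
\begin{equation}
h|\beta|\lesssim\|\omega\|_*+h\|\mathcal N_1\|_* . \label{beta}
\end{equation}
Next,
\[
\mathcal E'=\langle[d_s,\mathcal L+\Phi]\omega,\omega\rangle+2\langle\Phi\omega,\partial_\xi\mathcal L\omega\rangle-2\sum\beta_j\langle\mathcal LY_j,\omega\rangle+2\langle(\mathcal L+\Phi)\omega,\mathcal N_1\rangle .
\]
The commutator with $W$ is bounded by (\ref{W}). The commutators with the other terms of $\mathcal L$ are terms of the same form with bounded coefficients, and $[d_s,\Phi]=O(r^2)$. So the first term is $O(\|\omega\|_*^2)$. So is the second, because
\[
\langle\Phi\omega,\partial_\xi\mathcal L\omega\rangle=-\int\omega\nabla\Phi\cdot\nabla\partial_\xi^{-1}\omega-\frac{\rho'}{2\rho}\int(\eta\cdot\nabla\Phi)\omega^2-3\int\Phi W_\xi\omega^2 .
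\]
In the third term, the factor $h$ in (\ref{LY}) cancels the factor $1/h$ allowed by (\ref{beta}). The same cancellation occurs in
\[
\langle\omega,V\rangle'=\langle\omega,d_sV-h^{-1}\mathcal LY_1\rangle-\sum\beta_j\langle Y_j,V\rangle+\langle\mathcal N_1,V\rangle=O(\|\omega\|_*+\|\mathcal N_1\|_*).
\]

Now put $\mathcal F=\mathcal E+C_0\langle\omega,V\rangle^2+h^2|\alpha|^2$. By (\ref{coer}), $\mathcal F\gtrsim\|\omega\|_*^2+h^2|\alpha|^2\gtrsim h^2\|v\|_*^2$. By (\ref{gj}), $\|\mathcal N_1\|_*\lesssim\|\mathcal N\|_*+\mathcal F^{1/2}$. Collecting the estimates, we find
\[
|\mathcal F'|\lesssim\mathcal F+\mathcal F^{1/2}\|\mathcal N\|_* ,
\]
and Gronwall's inequality gives (\ref{stab}).

\section{Collapse}

\subsection{Exact solution}

The parameters are chosen in the order $m$, $d$, $N$, $J$, $s_0$, each large compared with the preceding ones. Let $\|f\|_{(\gamma)}=\|w^\gamma\hat f\|_2$, where $w=(1+k^4+|l|^2)^{1/4}$, and let $\|f\|_+=\|f\|_E+\|\partial_x\Lambda f\|_E$. The function $\Theta=(1+|k|\Lambda)^{1/3}$ satisfies $w\lesssim\Theta\lesssim(1+\Lambda)^{1/2}$, and $w^{-3}\in L^2(\mathbb R^3)$. The H\"older and Young inequalities therefore give
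\begin{equation}
\begin{gathered}
\|f\|_\infty+\|f_x\|_\infty\lesssim\|f\|_{(4)}\lesssim\|f\|_+,\qquad\|\partial_x(fg)\|_E\lesssim\|f\|_{(3)}\|g\|_{(3)},\\
\|f\|_{(3)}+\|\partial_x\Lambda f\|_2\lesssim\|f\|_E^{1/3}\|f\|_+^{2/3}.
\end{gathered}\label{emb}
\end{equation}

For three wave vectors with zero sum and $w_1\ge w_2\ge w_3$, the mean value theorem gives $|\sum k_iw_i^{2\gamma}|\lesssim w_1^\gamma w_2^\gamma w_3$ for $\gamma\ge4$. The nonlinear term of (\ref{KP}) thus contributes at most $C\|u\|_{(4)}\|u\|_{(\gamma)}^2$ to the derivative of $\|u\|_{(\gamma)}^2$. The usual energy method then gives local solutions in either direction of time, also with a smooth force. They continue as long as $\|u\|_{(4)}$ is bounded.

For a large $\bar s$, let $u$ solve
\[
u_t=\partial_x\big(\Lambda u-3u^2+\vartheta(s-\bar s)e\big)
\]
backward in time, with $u=U$ for $s\ge\bar s+1$. It is axisymmetric by uniqueness. The difference $\varepsilon=u-U$ satisfies
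\begin{equation}
\varepsilon_t=\partial_x\big(\Lambda\varepsilon-6U\varepsilon-3\varepsilon^2-(1-\vartheta)e\big). \label{eps}
\end{equation}
It is the Duhamel integral of an $x$-derivative that vanishes near $s=\bar s+1$. By induction the same holds for $\varepsilon_j=\partial_t^j\varepsilon$, $j\le m+1$, so these functions are continuous in $E$. Each step uses four units of $\gamma$, which are available for large $d$. The $L^2$ estimate with a truncated weight shows that $|y|\varepsilon\in L^2$.

Suppose that on some interval of $s$ ending at $\bar s+1$
\begin{equation}
\|y\varepsilon\|_2+\sum_{j\le m}\|\varepsilon_j\|_E+\sum_{j<m}\|\varepsilon_j\|_+\le h^{N/2}. \label{boot}
\end{equation}
We shall improve this bound. Below, the exponents $C$ depend only on $m$, and no constant depends on $\bar s$.

Apply (\ref{stab}) to $v=h\varepsilon$, treating the last two terms of (\ref{eps}) as the force. The norm $\|h\varepsilon\|_*$ is equivalent to $\|\varepsilon\|_E+\|y\varepsilon\|_2$ up to fixed powers of $h$. By (\ref{acc}), (\ref{emb}) and (\ref{boot}), the force is $O(h^N)$ in the latter norm. The growth rate in (\ref{stab}) is independent of $J$, and hence of $N$. For large $N$ we get
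\begin{equation}
\|\varepsilon\|_E+\|y\varepsilon\|_2\lesssim h^{N-C}. \label{low}
\end{equation}

Put $\mathcal A_j=h^N+\sum_{i\le j}\|\varepsilon_i\|_E$ and let $1\le j\le m$. Expressing $\partial_x\Lambda\varepsilon_i$ from the differentiated equation (\ref{eps}), we have
\[
\sum_{i<j}\|\varepsilon_i\|_+\lesssim h^{-C}\Big(\mathcal A_j+\sum_{i<j}\|\varepsilon_i\|_{(3)}\Big).
\]
The last sum is absorbed by means of (\ref{emb}) and Young's inequality. Using (\ref{emb}) and the equation once more, we obtain
\begin{equation}
\sum_{i<j}\|\varepsilon_i\|_+\lesssim h^{-C}\mathcal A_j,\qquad\|\varepsilon_j\|_2+\sum_{i<j}\|\varepsilon_i\|_{(3)}\lesssim h^{-C}\mathcal A_{j-1}^{1/3}\mathcal A_j^{2/3}. \label{interp}
\end{equation}
The equation for $\varepsilon_j$ has the form $\partial_t\varepsilon_j=\partial_x(\Lambda-6u)\varepsilon_j+\partial_x\mathcal G_j$. Here $\mathcal G_j$ consists of the force and of products involving only the $\varepsilon_i$ with $i<j$ and time derivatives of $U$. Hence
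\[
\frac d{dt}\int\varepsilon_j(\Lambda-6u)\varepsilon_j=-6\int u_t\varepsilon_j^2+2\int\partial_x\mathcal G_j\,(\Lambda-6u)\varepsilon_j=O\big(h^{-C}\mathcal A_{j-1}^{1/3}\mathcal A_j^{5/3}\big).
\]
We have used $\|u\|_\infty+\|u_t\|_\infty\lesssim h^{-C}$, which follows from (\ref{boot}) because $m\ge2$. By (\ref{interp}), the quadratic form on the left differs from $\|\varepsilon_j\|_E^2$ by a quantity with the same bound.

The power $5/3$ is less than $2$, and this rules out exponential growth. Indeed, suppose that $\mathcal A_{j-1}\lesssim h^{N_1}$. Put $N_2=N_1-3C$ and $\mathcal B=\sup h^{-N_2}\mathcal A_j$. Integration from $\bar s+1$ gives $\mathcal B^2\lesssim1+\mathcal B^{5/3}$, so $\mathcal A_j\lesssim h^{N_2}$.

Starting from (\ref{low}), after $m$ steps we find that the left-hand side of (\ref{boot}) is $O(h^{N-C})$. For large $N$ and $s_0$ this is less than $\frac12h^{N/2}$. By continuity, the solution exists and satisfies (\ref{boot}) for all $s\ge s_1$.

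Now let $\bar s\to\infty$. By (\ref{boot}), a subsequence converges strongly on compact sets of space-time. The limit $u=U+\varepsilon$ solves (\ref{KP}) with no force and still satisfies (\ref{boot}). We place $t=0$ at $s=s_1$.

It remains to check the smoothness. Since $w^3\lesssim1+|k|\Lambda$, the equation gives
\[
\|\partial_t^ju\|_{(\gamma+2)}\lesssim\|\partial_t^ju\|_2+\|\partial_t^{j+1}u\|_{(\gamma-1)}+\|\partial_t^j(u^2)\|_{(\gamma)}.
\]
We start from $\gamma=4$, $j<m$, and gain two units of $\gamma$ for each time derivative given up. Thus $\|u\|_{(2m+2)}$ is locally bounded in time, and $u\in C([0,T);H^m)$. Since $u_t\in E$, both $P$ and $\mathcal H$ are conserved.

\subsection{Asymptotics and the sign of the Hamiltonian}

Put $R=h\rho$ and $X=\kappa s+a$. Formula (\ref{main}) and the laws for $R$ and $X$ follow from (\ref{par}), (\ref{close}), (\ref{boot}) and the convergence $b\to u_*$. The limit of $\tau\max|u|$ is $\max|Q|=Q(0)=4/3$. To leading order the momentum of the ring is $P_r=\pi\rho\mathcal P=\frac83\pi^2n$, which tends to $P_c$.

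In computing $\tau I_1$ and $\tau I_2$ we may replace $\chi q$ by $q_0$ and $r$ by $\rho$, and omit $b$ and $\varepsilon$. By (\ref{q2}), (\ref{q1}), (\ref{b}) and (\ref{boot}), the error is $O(h^{4/5})$. From (\ref{int}) and (\ref{chain}) we then find
\[
\tau I_1=\tfrac43\nu P_r+O(h^{4/5}),\qquad\tau I_2=\big[\tfrac23\nu+2(\rho/4-p)^2\big]P_r+O(h^{4/5}).
\]
Both tend to $\frac43P_c$. Conservation of $\mathcal H$ gives the same limit for $\tau I_3$, which proves (\ref{rates}).

At $s=s_1$ we also have $\|b\|_2\lesssim h^{4/5}$, so that $\tau I_3=\frac43\nu P_r+O(h^{4/5})$. By (\ref{f45}), $n-\rho_0=O(h^{4/5})$. Expanding in $\sigma$, we obtain at this time
\[
\tau\mathcal H=P_r\big[(\rho/4-p)^2-\nu/3\big]+O(h^{4/5})=\tfrac14\rho_0P_c(\sigma-\sigma')+O(h^{4/5}).
\]
According to (\ref{sigma}) and (\ref{f45}), $\sigma-\sigma'=\pm2\exp(-1)h_0^{1/2}+O(h_0^{4/5})$ at $s=s_1$. For large $s_0$ the Hamiltonian therefore has the chosen sign, and $\|u_*\|_2\le h_0^{4/5}\le\delta$. The Theorem is proved.

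\subsection{Comparison with the collapse hierarchy}

After rescaling, a ring that captures the momentum $P_0$ obeys the laws
\[
R^2\simeq\frac{\sqrt3P_0}{2\pi^2}\,\tau,\qquad\max|u|\simeq\frac{\sqrt3P_0}{8\pi^2\tau},\qquad X\simeq\frac{\sqrt3P_0}{8\pi^2}\ln\frac1\tau .
\]
The ring shrinks to a point, and this point recedes logarithmically along the axis.

In the quasiclassical hierarchy \cite{Kuz} the cavity has one longitudinal size $\tau^{1-\alpha}$ and one transverse size $\tau^{1-\alpha/2}$. Its momentum is then proportional to $\tau^{3-4\alpha}$, which leads to the restriction $\alpha\le3/4$. The ring has two transverse sizes, the radius $\tau^{1/2}$ and the thickness $\tau$. Its longitudinal size is $\tau^{1/2}$, so its volume is of order $\tau^2$, and the amplitude $\tau^{-1}$ corresponds to a finite momentum. The restriction $\alpha\le3/4$ is thus a property of that family of substitutions and does not hold for all solutions of the KP equation.

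\section{Conclusion}

We have proved that smooth acoustic waves of finite energy in a medium with positive dispersion can undergo a strong collapse. An axisymmetric ring with a lump as its cross section contracts according to (\ref{fall}). Conservation of momentum forces the lump to become narrower and higher as the ring becomes shorter. The radiation carries away only a part of the momentum, which can be made arbitrarily small. Such collapse occurs for both signs of $\mathcal H$ and for arbitrarily small $P$. In particular, a negative Hamiltonian is not necessary for collapse.

Several questions remain open. We have constructed particular solutions and have not shown that $\mathcal H<0$ is sufficient for collapse, which is the general question posed in \cite{Kuz}. Estimate (\ref{stab}) runs backward in time and does not imply that the ring regime is stable, even among axisymmetric solutions. Without this symmetry, the transverse instability of the lump \cite{KT} suggests that a perturbed ring will break up. The existence of the weak self-similar collapse with $\alpha=2/3$ is also not addressed by our method.

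\end{document}
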